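\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\E{\mathbf{E}}
\newcommand\PP{\mathbf{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\newcommand\md{\mathsf{d}}
\newcommand\mU{\mathsf{u}}
\newcommand\mj{\mathsf{j}}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}

\title[Error term -- CLT for quadratic forms]{On the error term in the central limit theorem for quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S_n$ be a sum of $n$ independent copies of a random vector with four moments, in dimension $5\le d\le\infty$, and let $Q$ be a nondegenerate quadratic form. We prove that the two-term Edgeworth expansion of $Q(S_n/\sqrt n+a)$ holds with error $o(1/n)$, uniformly for bounded $a$, if and only if an arithmetic obstruction is absent. No smoothness condition is needed. When the obstruction is present, $d$ is finite and the centre is rational, we show that the missing term is an explicit almost periodic function.
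\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a real separable Hilbert space of dimension $d$, with $5\le d\le\infty$. Fix a bounded injective self-adjoint operator $A$ on $H$, and write
\[
B(y,z)=\langle Ay,z\rangle,\qquad Q(y)=B(y,y).
\]
Let $X,X_1,X_2,\dots$ be independent identically distributed random vectors in $H$. We assume throughout that $\E X=0$, that $\E|X|^4<\infty$, and that the covariance operator $C$ of $X$ is injective. Put $S_n=X_1+\dots+X_n$, let $N$ be a centred Gaussian vector with covariance $C$, and consider for $x\in\RR$ and $a\in H$ the functions
\[
F_n(x,a):=\PP\big(Q(S_n/\sqrt n+a)\le x\big),\qquad \Phi(x,a):=\PP\big(Q(N+a)\le x\big).
\]
By the central limit theorem $F_n-\Phi$ tends to zero. We study the asymptotics of this difference.

The model is the work of Esseen \cite{Es} on real random variables, where the error in the central limit theorem has order $n^{-1/2}$. He determined it up to $o(n^{-1/2})$. For non-lattice distributions it is the first Edgeworth term, and for lattice distributions one has to add a periodic sawtooth function. In the same paper he obtained the bound $O(n^{-d/(d+1)})$ for centred balls in $\RR^d$.

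The correct order of magnitude for quadratic forms was found much later. G\"otze \cite{G79} proved $O(n^{-1+\eps})$ in large dimension. Bentkus and G\"otze proved
\begin{equation}\label{GZ}
\sup_x|F_n(x,0)-\Phi(x,0)|\ll \frac1n
\end{equation}
for $d\ge5$ under an independence assumption on the coordinates \cite{BG96}, and for $d\geq 9$ in general \cite{BG97}. Finally G\"otze and Zaitsev \cite{GZ} proved \eqref{GZ} for all $d\ge5$. For $a\ne0$ the same bound holds after subtracting one Edgeworth term \cite{BG97,GZ}. For recent work on the dependence of such bounds on the dimension and the covariance, see \cite{NSSU,Zh}.

These results bound the term of order $1/n$ without identifying it. There is a natural candidate. For a smooth function $u$ on $H$, let $\partial_vu$ be the derivative in the direction $v$, and set
\[
L_3u=\E\,\partial_X^3u,\qquad L_4u=\E\,\partial_X^4u-\E\,\partial_N^4u,\qquad
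\mathcal E_n=1+\frac{L_3}{6\sqrt n}+\frac{L_4}{24n}+\frac{L_3^2}{72n}.
\]
The \emph{two-term Edgeworth expansion} of $F_n$ is
\[
G_n(x,a):=\mathcal E_n\Phi(x,a),
\]
where $\mathcal E_n$ acts in the variable $a$. It is known that $F_n-G_n=o(1/n)$ under Cram\'er's condition when $d<\infty$ \cite[\S20]{BR}, and under related smoothness conditions when $d=\infty$ \cite{G79,Be,BGZ}. Cram\'er's condition excludes every discrete distribution. On the other hand some condition is needed, since $F_n$ can have jumps of order $1/n$. As far as we know, it has remained open for which $X$ and $Q$ the expansion is valid. We answer this question.

\begin{definition}
Let $\Sigma$ be the support of the law of $X_1-X_2$. The pair $(X,Q)$ is \emph{arithmetic} if there is $h>0$ such that $B(y,z)\in h\ZZ$ for all $y,z\in\Sigma$.
\end{definition}

For $d<\infty$ this means that $\Sigma$ generates a lattice, and that on this lattice $Q$ is a multiple of an integral form.

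\begin{teo}\label{main}
Let $5\le d\le\infty$ and $\rho>0$.
\begin{enumerate}
\item[(i)] If $(X,Q)$ is not arithmetic, then
\begin{equation}\label{main:eq}
\lim_{n\to\infty}\;n\sup_{|a|\le\rho}\;\sup_{x\in\RR}\,|F_n(x,a)-G_n(x,a)|=0.
\end{equation}
\item[(ii)] If $(X,Q)$ is arithmetic, then for every large $n$ there is $a_n$ with $|a_n|\le\rho$ such that $F_n(\cdot,a_n)$ has a jump of size $\gg1/n$. In particular \eqref{main:eq} fails.
\end{enumerate}
\end{teo}

\begin{rmk}
In $\RR^d$, part (i) applies to every distribution that is not carried by a translate of a lattice, and to every nondegenerate $Q$, definite or not. No Diophantine condition is imposed on the atoms of $X$. Four moments are needed already to define $G_n$, and the statement is false for $d=4$ (see Section \ref{section:four}).
\end{rmk}

Write $\Phi'=\partial_x\Phi$ for the limiting density. Theorem \ref{main} gives the asymptotic constant in \eqref{GZ}, as well as a local limit theorem.

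\begin{cor}\label{local}
Assume that $(X,Q)$ is not arithmetic. Then
\[
\lim_{n\to\infty}n\sup_x|F_n(x,0)-\Phi(x,0)|=\sup_x\Big|\Big(\frac{L_4}{24}+\frac{L_3^2}{72}\Big)\Phi(x,0)\Big|.
\]
Moreover, for fixed $h>0$ we have, uniformly in $y\in\RR$,
\[
\PP\big(y<Q(S_n)\le y+h\big)=\frac hn\,\Phi'(y/n,0)+o(1/n).
\]
\end{cor}

We next describe what replaces Esseen's sawtooth function. Let $d<\infty$ and let $(X,Q)$ be arithmetic. After a linear change of variables $\Sigma$ generates $\ZZ^d$, so that $X\in b+\ZZ^d$ for any point $b$ in the support of $X$. Fix $\omega\in\QQ^d$, and rescale $Q$ so that $Q(\omega+\ZZ^d)\subset\ZZ$. Put $e(x)=e^{2\pi ix}$. For $\theta\in\QQ/\ZZ$ with denominator $q$ define the Gauss sum
\[
\mathfrak g(\theta)=(2q)^{-d}\sum_{m\in(\ZZ/2q\ZZ)^d}e\big(\theta\,Q(m+\omega)\big),
\]
and let
\begin{equation}\label{def:W}
W(y):=\frac12-\{y\}+\sum_{0\ne\theta\in\QQ/\ZZ}\mathfrak g(\theta)\,\frac{e(-\theta\lfloor y\rfloor)}{1-e(\theta)}.
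\end{equation}

\begin{teo}\label{arith}
In this setting the series \eqref{def:W} converges absolutely and uniformly. As $n\to\infty$ we have
\[
F_n(x,a)=G_n(x,a)+\frac{\Phi'(x,a)}{n}\,W(nx)+o(1/n),
\]
uniformly for $x\in\RR$ and for $|a|\le\rho$ such that $nb+\sqrt n\,a\in\omega+\ZZ^d$.
\end{teo}

\begin{rmk}
For $X$ with values in $\ZZ^d$ one can take $a=\omega=0$. The function $W$ is a uniform limit of periodic functions of mean zero. Its jump at an integer $k$ is the singular series $\sum_{\theta\in\QQ/\ZZ}\mathfrak g(\theta)e(-\theta k)$. We do not compute the additional term for other centres, or for arithmetic pairs with $d=\infty$.
\end{rmk}

Our last result concerns Pearson's statistic $\chi^2_n=\sum_{i=1}^k(n_i-np_i)^2/(np_i)$, where $(n_1,\dots,n_k)$ is multinomial with $n$ trials and cell probabilities $p_i>0$. Let $\mathcal K_m$ be the chi-square distribution function with $m$ degrees of freedom, and put $\Pi=\sum_i1/p_i$.

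\begin{cor}\label{pearson}
Let $k\ge6$. The expansion
\begin{align*}
\PP(\chi_n^2\le x)=\mathcal K_{k-1}(x)&+\frac{\Pi-k^2-2k+2}{8n}\,(\mathcal K_{k+3}-2\mathcal K_{k+1}+\mathcal K_{k-1})(x)\\
&+\frac{5\Pi-3k^2-6k+4}{24n}\,(\mathcal K_{k+5}-3\mathcal K_{k+3}+3\mathcal K_{k+1}-\mathcal K_{k-1})(x)+o(1/n)
\end{align*}
holds uniformly in $x$ if and only if some $p_i$ is irrational.
\end{cor}

\begin{rmk}
The formal expansion goes back to Hoel \cite{Ho}. Yarnold \cite{Ya} showed that in general a lattice point remainder has to be added to it, and G\"otze and Ulyanov \cite{GU} obtained the bound $O(1/n)$ for $k\ge6$.
\end{rmk}

\begin{rmk}
For lattice-valued $X$, Theorem \ref{main}(i) is a close relative of the bound $o(r^{d-2})$ for the lattice point remainder of irrational ellipsoids, due to Bentkus and G\"otze \cite{BG99} for $d\ge9$ and to G\"otze \cite{G04} for $d\ge5$. We use several ideas from this circle. The symmetrization inequality is from \cite{G79}. The passage from general distributions to theta series and to the space of lattices follows the plan of \cite{GZ}. The gain over the trivial use of a mean value theorem, obtained by extracting a small power of the supremum, is as in \cite{BGHM}.

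Two further ingredients lead to $o(1/n)$ for arbitrary $X$. One is an expansion of the characteristic function on a long interval under four moments only (Proposition \ref{low}). The other is the fact that this function tends to zero at frequencies of order $n$ unless $(X,Q)$ is arithmetic (Lemma \ref{decay}).
\end{rmk}

\section{Preliminaries}\label{section:prelim}

From now on $n$ is large and $|a|\le\rho$. Implied constants and $o$-terms may depend on the law of $X$, on $Q$ and on $\rho$, but are uniform in $x$ and $a$. We put
\[
(D,T)=\begin{cases}(5,\;n^{9/20})&\text{if }d<\infty,\\ (90,\;n^{1/40})&\text{if }d=\infty,\end{cases}
\]
so that $D\le d$ and $T^{-D/2}=n^{-9/8}$ in both cases. For a family of smooth functions $u$ on $H$ we write $u=\OO(\eta)$ if for every $j\ge0$ there is $l_j$ such that
\[
\|\nabla^ju(y)\|\ll_j\eta\,(1+|y|)^{l_j}
\]
uniformly in the family.

\subsection{The Gaussian terms}
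Let $w_t(y)=e^{itQ(y)}$. Then
\begin{equation}\label{w-bound}
\|\nabla^jw_t(y)\|\ll_j|t|(1+|t|)^{j-1}(1+|y|)^j,\qquad j\ge1.
\end{equation}
Set $\gamma_{t,\sigma}(y)=\E\,w_t(y+\sigma N)$, $\gamma_t=\gamma_{t,1}$, and $\mu(t)=\min(|t|,|t|^{-D/2})$.

\begin{lemma}\label{gauss}
For $1/2\le\sigma\le1$ we have $\gamma_{t,\sigma}(y)\ll(1+|t|)^{-D/2}$ and $\nabla\gamma_{t,\sigma}=\OO(\mu(t))$.
\end{lemma}

\begin{proof}
For $|t|\le1$ this follows from \eqref{w-bound}, so let $|t|>1$. If $q$ is a real quadratic polynomial on $\RR^k$ with nondegenerate quadratic part $q_0$, and $\psi$ is a Schwartz function, then Parseval's formula gives
\begin{equation}\label{fresnel}
\Big|\int_{\RR^k}e^{itq(z)}\psi(z)\,dz\Big|\ll_{q_0}|t|^{-k/2}\|\widehat\psi\|_1.
\end{equation}
For $d<\infty$ we move the derivatives onto the density of $\sigma N$ and apply \eqref{fresnel} with $k=d$.

For $d=\infty$, the operator $C^{1/2}AC^{1/2}$ is compact, self-adjoint and injective. Let $(e_i)$ be an orthonormal basis of eigenvectors. We can write $N=\sum_iz_iC^{1/2}e_i$ with independent standard normal variables $z_i$, and $Q$ is diagonal in these variables with nonzero coefficients. Given $j\ge0$, take $k=D+2j$ and condition on $N'=\sum_{i>k}z_iC^{1/2}e_i$. A derivative of $w_t(y+\sigma N)$ of order $j$ in unit directions equals $w_t(y+\sigma N)$ times a polynomial in $z_1,\dots,z_k$ of degree at most $j$, with coefficients $\ll|t|^j(1+|y|+|N'|)^j$. By \eqref{fresnel} its expectation is $\ll|t|^{j-k/2}(1+|y|)^j$, as required.
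\end{proof}

Put $g_n(t,a)=\mathcal E_n\gamma_t(a)$, so that $g_n(t,a)\ll(1+|t|)^{-D/2}$. Lemma \ref{gauss} allows us to differentiate the inversion formula for $\Phi$ with respect to $a$. Hence $G_n$ is well defined, and
\begin{equation}\label{inversion}
G_n(x,a)=\frac12-\frac1{2\pi i}\,\mathrm{p.v.}\!\int_\RR e^{-itx}g_n(t,a)\,\frac{dt}t.
\end{equation}
It follows that $G_n$ tends to $0$ and $1$ at $-\infty$ and $+\infty$ respectively, and that
\begin{equation}\label{G-derivatives}
\partial_xG_n=\Phi'+O(n^{-1/2}),\qquad |\Phi'|+|\partial_x\Phi'|+|\partial_x^2G_n|\ll1.
\end{equation}
Esseen's smoothing inequality \cite[XVI.3]{Fe} therefore gives, for any $U>0$ and any distribution function $F$ with characteristic function $f$,
\begin{equation}\label{esseen}
\sup_x|F(x)-G_n(x,a)|\ll\int_{-U}^U|f(t)-g_n(t,a)|\,\frac{dt}{|t|}+\frac1U.
\end{equation}

\subsection{Truncation}
Fix a point $b$ in the support of $X$. Let $X^*=X$ if $|X|\le\sqrt n$, and $X^*=b$ otherwise. For the corresponding sum $S_n^*$ we have
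\begin{equation}\label{truncation}
\PP(S_n^*\ne S_n)\le n\,\PP(|X|>\sqrt n)=o(1/n).
\end{equation}
We will work with the characteristic function
\[
f_n(t,a)=\E\,w_t(S_n^*/\sqrt n+a).
\]
The vector $Y=X^*/\sqrt n$ satisfies $|Y|\le1$, and by dominated convergence
\[
\eps_n:=\E|X|^4\mathbf 1_{|X|>\sqrt n}+n^2\,\E|Y|^5+n^{-1/2}\longrightarrow0.
\]
If $\ell$ is a $k$-linear form on $H$ with $1\le k\le4$, then
\begin{equation}\label{moments}
\big|\E\,\ell(Y,\dots,Y)-n^{-k/2}\,\E\,\ell(X,\dots,X)\big|\le2\|\ell\|\,\eps_nn^{-2}.
\end{equation}
In particular $|\E Y|\ll n^{-2}$ and $\E|Y|^2\ll1/n$. By Rosenthal's inequality, sums of at most $n$ independent copies of $Y$ have bounded moments of every order.

\subsection{Lattices}
For a lattice $\Lambda\subset\RR^k\times\RR^k$, let $\alpha(\Lambda)$ be the largest value of $1/\mathrm{covol}(\Lambda')$, where $\Lambda'$ runs over the subgroups of $\Lambda$. Here the covolume is taken in the span of $\Lambda'$, and equals $1$ for $\Lambda'=0$. The group $\mathrm{SL}(2,\RR)$ acts on $\RR^k\times\RR^k$ as the sum of $k$ copies of its standard representation. For $c>0$ and $g\in\mathrm{SL}(2,\RR)$ we have
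\begin{equation}\label{alpha-facts}
\sum_{v\in\Lambda}e^{-c|v|}\ll_{c,k}\alpha(\Lambda),\qquad\alpha(g\Lambda)\le\|g\|^k\alpha(\Lambda).
\end{equation}
The first bound holds because every unit ball contains $\ll\alpha(\Lambda)$ points of $\Lambda$ (see \cite[Lemma 2]{Sc}). The second holds because $g^{-1}$ has only $k$ singular values that can exceed $1$, all equal to $\|g\|$. Also, by Minkowski's theorem, $\alpha(\Lambda)\ll1$ if all nonzero vectors of $\Lambda$ have length $\gg1$.

We need the following mean value theorem of G\"otze and Margulis, proved in \cite[Section 4]{BGHM} and used also in \cite{GZ}.

\begin{prop}\label{GM}
Let $2/k<\beta\le1/2$. For every $g\in\mathrm{SL}(2,\RR)$ and every lattice $\Lambda\subset\RR^k\times\RR^k$ we have
\[
\int_{\mathrm{SO}(2)}\alpha(g\,\mathsf k\,\Lambda)^\beta\,d\mathsf k\ll_{\beta,k}\|g\|^{\beta k-2}\,\alpha(\Lambda)^\beta.
\]
\end{prop}

For $M\in\mathrm{GL}(k,\RR)$ we write $\Lambda_M=\ZZ^k\times M\ZZ^k$, and we set
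\[
\md_r=\begin{pmatrix}r&0\\0&1/r\end{pmatrix},\qquad
\mU_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\mj=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
If $M$ stays in a compact set, then
\begin{equation}\label{shear}
\alpha(\mU_s\Lambda_M)+\alpha(\mU_s\,\mj\Lambda_M)\ll1\qquad\text{uniformly for }s\in\RR.
\end{equation}
Indeed, $\mU_s$ preserves the second component of a vector, and it fixes the vector if that component vanishes. So the nonzero vectors of both lattices have length $\gg1$.

\section{Expansion at low frequencies}\label{section:low}

In this section we compare $f_n$ and $g_n$ in the range $|t|\le T$, where the arithmetic of $X$ plays no role.

\begin{prop}\label{low}
We have
\[
\int_{-T}^T|f_n(t,a)-g_n(t,a)|\,\frac{dt}{|t|}=o(1/n).
\]
\end{prop}

\begin{proof}
Consider the commuting operators
\[
Pu(y)=\E\,u(y+Y),\qquad Ru(y)=\E\,u(y+N/\sqrt n),\qquad\Delta=P-R.
\]
Then $f_n(t,a)=P^nw_t(a)$ and $\gamma_t=R^nw_t$. Suppose that $\nabla u=\OO(\eta)$. Taylor's formula with a remainder of order five, together with \eqref{moments}, gives
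\begin{equation}\label{taylor}
\Delta u=\frac{L_3u}{6n^{3/2}}+\frac{L_4u}{24n^2}+\OO\Big(\frac{\eps_n\eta}{n^2}\Big),\qquad (R-1)u=\OO\Big(\frac\eta n\Big).
\end{equation}
In particular $\Delta u=\OO(n^{-3/2}\eta)$. The bound for $\nabla^j\Delta u$ uses only the derivatives of $u$ of orders $j+1,\dots,j+5$.

Expand $(R+\Delta)^n$, and sort the products with at least three factors $\Delta$ by the position of the third one. This gives Bergstr\"om's identity \cite{Bg}
\begin{equation}\label{bergstrom}
P^n=R^n+n\Delta R^{n-1}+\binom n2\Delta^2R^{n-2}+\sum_{k=0}^{n-3}\binom{n-1-k}2\Delta^3P^kR^{n-3-k}.
\end{equation}
Lemma \ref{gauss} applies to $R^{n-1}w_t$ and $R^{n-2}w_t$, so by \eqref{taylor} both are equal to $\gamma_t+\OO(\mu(t)/n)$. Using \eqref{taylor} again we obtain
\begin{align*}
n\Delta R^{n-1}w_t&=\frac{L_3\gamma_t}{6\sqrt n}+\frac{L_4\gamma_t}{24n}+\OO\Big(\frac{\eps_n\mu(t)}n\Big),\\
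\binom n2\Delta^2R^{n-2}w_t&=\frac{L_3^2\gamma_t}{72n}+\OO\Big(\frac{\mu(t)}{n^{3/2}}\Big).
\end{align*}
The function $\mu(t)/|t|$ is integrable, and the coefficients in the last sum of \eqref{bergstrom} add up to less than $n^3$. It is thus enough to prove that $U_t=P^kR^{n-3-k}w_t$ satisfies
\begin{equation}\label{remainder}
n^3\int_{-T}^T|\Delta^3U_t(a)|\,\frac{dt}{|t|}\ll n^{-9/8}
\end{equation}
uniformly in $k$. Note that $U_t(y)=\E\,w_t(y+Z)$ for a random vector $Z$ with bounded moments of every order. Hence $U_t$ also satisfies \eqref{w-bound}.

If $d=\infty$, this gives $\Delta^3U_t(a)\ll n^{-9/2}|t|(1+|t|)^{14}$. The left side of \eqref{remainder} is then $\ll n^{-3/2}T^{15}=n^{-9/8}$.

Let now $d<\infty$. We claim that
\begin{equation}\label{U-claim}
\nabla U_t=\OO(\min(1,|t|))\qquad\text{for }|t|\le T.
\end{equation}
This bounds the left side of \eqref{remainder} by $O(n^{-3/2}\log n)$ and finishes the proof. For $|t|\le1$ the claim follows from \eqref{w-bound}, so assume $1\le|t|\le T$.

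Let $v$ be the characteristic function of either $Y$ or $N/\sqrt n$. Since $n\,\mathrm{Cov}(Y)\to C$ and $\E|Y|^3\ll n^{-3/2}$, there are $c,\delta>0$ such that for $|\xi|\le\delta\sqrt n$
\[
|v(\xi)|\le e^{-c|\xi|^2/n},\qquad|\nabla v(\xi)|\ll\frac{1+|\xi|}n,\qquad\|\nabla^jv(\xi)\|\ll_j\frac1n\quad(j\ge2).
\]
The characteristic function of $Z$ is a product of $n-3$ such factors. By Leibniz's rule its $j$-th derivative is $\ll_j(1+|\xi|)^je^{-c|\xi|^2/2}$ in this range.

Choose an even Schwartz function $\Psi$ whose Fourier transform equals $1$ near the origin and is supported in $|\xi|\le\delta$. Put $\Psi_n(y)=n^{d/2}\Psi(\sqrt n\,y)$, and let $\psi$ be the convolution of $\Psi_n$ with the law of $Z$. We have just shown that $\psi$ stays in a bounded subset of the Schwartz space. Write
\[
\nabla^jU_t(y)=\int\nabla^jw_t(y+z)\,\psi(z)\,dz+\E\big(\nabla^jw_t-\Psi_n*\nabla^jw_t\big)(y+Z).
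\]
The first term is $\ll_j1$, as we see by integrating by parts $j$ times. The kernel $\Psi$ has integral $1$ and all its other moments vanish. Hence, by Taylor's formula and \eqref{w-bound}, the second term is
\[
\ll_{j,m}n^{-m/2}\,T^{j+m}(1+|y|)^{j+m}
\]
for every $m\ge1$. For $m=9j$ we have $n^{-m/2}T^{j+m}=1$, and \eqref{U-claim} follows.
\end{proof}

\section{Analysis of the characteristic function}\label{section:high}

For $|t|>T$ we only need upper bounds on $f_n$. We put $r=\sqrt n$ and
\[
\varphi_n(s)=\sup_{c\in H}\big|\E\,e^{isQ(S_n^*+c)}\big|.
\]
This function is even, and $|f_n(t,a)|\le\varphi_n(t/n)$.

\subsection{Reduction to lattices}
We begin with G\"otze's symmetrization inequality. It holds for any distribution in place of that of $X^*$.

\begin{lemma}\label{symm}
Let $m=\lfloor n/3\rfloor$, and let $U,V$ be independent sums of $m$ independent copies of $X_1^*-X_2^*$. Then $\varphi_n(s)^2\le\E\,e^{2isB(U,V)}$.
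\end{lemma}

\begin{proof}
Let $S'$ be the sum of the first $m$ terms of $S_n^*$, and $S''$ the sum of the next $2m$. By conditioning we can absorb the remaining terms into $c$. Let $v$ be the characteristic function of $X^*$. Applying the Cauchy--Schwarz inequality in $S''$ and expanding the square, we get
\[
\big|\E\,e^{isQ(S'+S''+c)}\big|^2\le\E_U\big|\E_{S''}e^{2isB(U,S'')}\big|=\E\,|v(2sAU)|^{2m}.
\]
Since $|v|^{2m}$ is the characteristic function of $V$, the lemma follows.
\end{proof}

\begin{lemma}\label{theta}
Let $k\le d$ be a positive integer. There is a random matrix $M$, with values in a compact subset of $\mathrm{GL}(k,\RR)$ and with law independent of $n$ and $s$, such that for every $\beta>0$
\[
\varphi_n(s)^{2\beta}\ll_{\beta,k}r^{-k\beta}\;\E\,\alpha(\md_r\mU_s\Lambda_M)^\beta.
\]
If $k=1$ and $y,z$ are atoms of $X_1-X_2$ with $B(y,z)\ne0$, we can take $M=B(y,z)/\pi$.
\end{lemma}

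\begin{proof}
As $C$ is injective, $\Sigma$ spans a dense subspace of $H$. Choose linearly independent $y_1^0,\dots,y_k^0\in\Sigma$. The functionals $B(y_j^0,\cdot)$ are linearly independent on $\Sigma$, so there are $z_1^0,\dots,z_k^0\in\Sigma$ such that the matrix $(B(y_j^0,z_l^0))$ is invertible. Fix small balls around these $2k$ points.

Let $\nu$ be the image under $X_1-X_2$ of the restriction of $\PP$ to the event $|X_1|,|X_2|\le R_0$. If $R_0$ is large, each ball has $\nu$-measure at least $k\kappa$ for some $\kappa>0$. For $n\ge R_0^2$ the law of $X_1^*-X_2^*$ dominates $\nu$. Let $\mathbf y=(y_j)$ and $\mathbf z=(z_l)$ consist of independent random points, distributed according to the normalized restrictions of $\nu$ to the respective balls. If the balls are small enough, the matrix with entries
\[
M_{lj}=B(y_j,z_l)/\pi
\]
stays in a compact subset of $\mathrm{GL}(k,\RR)$. In the case of atoms we use balls of radius zero.

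Let $\chi$ be the common characteristic function of $U$ and $V$. From $1-x\le e^{-x}$ we get
\begin{equation}\label{poisson}
0\le\chi(\xi)\le\exp\Big(-m\int(1-\cos\langle\xi,y\rangle)\,d\nu(y)\Big)\le\exp\big(\E_{\mathbf y}\log\chi_{\mathbf y}(\xi)\big),
\end{equation}
where
\[
\chi_{\mathbf y}(\xi)=\exp\Big(-m\kappa\sum_{j=1}^k(1-\cos\langle\xi,y_j\rangle)\Big).
\]
The same holds with $\mathbf z$ in place of $\mathbf y$. For fixed $\mathbf y$, the function $\chi_{\mathbf y}$ is the characteristic function of $Z_{\mathbf y}=\sum_jJ_jy_j$, where the $J_j$ are independent integer-valued variables with characteristic function $e^{-m\kappa(1-\cos x)}$.

We now use H\"older's inequality in the form
\[
\E_U\exp\big(\E_{\mathbf y}\log h(U,\mathbf y)\big)\le\exp\big(\E_{\mathbf y}\log\E_Uh(U,\mathbf y)\big),
\]
which is Jensen's inequality for $h/\E_Uh$. Together with Lemma \ref{symm} and \eqref{poisson} it gives
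\[
\varphi_n(s)^2\le\E\,\chi(2sAU)\le\exp\big(\E_{\mathbf y}\log\E_U\chi_{\mathbf y}(2sAU)\big).
\]
By the symmetry of $B$ we have $\E_U\chi_{\mathbf y}(2sAU)=\E_J\chi(2sAZ_{\mathbf y})$. Repeating the step with $\mathbf z$, we find
\begin{equation}\label{geometric-mean}
\varphi_n(s)^{2\beta}\le\exp\big(\beta\,\E\log\vartheta_M(s)\big)\le\E\,\vartheta_M(s)^\beta,
\end{equation}
where, with $J=(J_1,\dots,J_k)$,
\[
\vartheta_M(s)=\E_J\chi_{\mathbf z}(2sAZ_{\mathbf y})=\E_J\exp\Big(-m\kappa\sum_{l=1}^k\big(1-\cos2\pi s(MJ)_l\big)\Big).
\]

It remains to bound $\vartheta_M$. In the formula
\[
\PP(J_1=j)=\frac1{2\pi}\int_{-\pi}^\pi e^{-m\kappa(1-\cos x)}e^{-ijx}\,dx
\]
we shift the path of integration by $-i\,\mathrm{sgn}(j)/r$. This changes the real part of $\cos x$ by $O(1/n)$, and so $\PP(J_1=j)\ll r^{-1}e^{-|j|/r}$. Since also $1-\cos2\pi x\ge8\,\mathrm{dist}(x,\ZZ)^2$ and $m\kappa\gg r^2$, we obtain from \eqref{alpha-facts}
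\[
\vartheta_M(s)\ll r^{-k}\sum_{j,l\in\ZZ^k}\exp\big(-r|l+sMj|-|j|/r\big)\ll r^{-k}\alpha(\md_r\mU_s\Lambda_M).
\]
Inserting this in \eqref{geometric-mean} proves the lemma.
\end{proof}

For small $s$ it is better to exchange the two factors of $\Lambda_M$. One checks that
\[
\md_r\mU_s=\begin{pmatrix}1&0\\1/(ns)&1\end{pmatrix}\md_{rs}\,\mU_{-1/s}\,\mj,
\]
and therefore, by \eqref{alpha-facts},
\begin{equation}\label{flip}
\alpha(\md_r\mU_s\Lambda_M)\ll\alpha(\md_{rs}\mU_{-1/s}\,\mj\Lambda_M)\qquad\text{for }s\ge1/n.
\end{equation}

\subsection{Pointwise bounds}
We give two estimates. The first holds for every pair $(X,Q)$, while the second uses the hypothesis of Theorem \ref{main}(i).

\begin{lemma}\label{small}
For $1/n\le s\le1/r$ we have $\varphi_n(s)\ll(ns)^{-D/2}$.
\end{lemma}

\begin{proof}
Take $k=D$ and $\beta=1$ in Lemma \ref{theta}. By \eqref{flip}, \eqref{alpha-facts} and \eqref{shear} we get $\varphi_n(s)^2\ll r^{-D}(rs)^{-D}$.
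\end{proof}

\begin{lemma}\label{decay}
If $(X,Q)$ is not arithmetic, then $\varphi_n\to0$ uniformly on compact subsets of $\RR\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $v$ be the characteristic function of $X$. Let $U_m$ and $V_{m'}$ be independent sums of $m$ and $m'$ independent copies of $X_1-X_2$, and put
\[
\Theta_{m,m'}(s)=\E\,e^{2isB(U_m,V_{m'})}=\E\,|v(2sAU_m)|^{2m'}.
\]
By \eqref{truncation}, and Lemma \ref{symm} applied to $X$, we have $\varphi_n(s)^2\le\Theta_{m,m}(s)+o(1)$ uniformly in $s$, where $m=\lfloor n/3\rfloor$. The function $\Theta_{m,m'}$ is continuous and nonnegative. It decreases in $m'$, and by symmetry also in $m$. By Dini's theorem it suffices to show that $\Theta_{m,m}(s)\to0$ for each fixed $s\ne0$.

Consider the closed subgroup
\[
\Gamma=\{y\in H:\ sB(y,z)\in\pi\ZZ\text{ for all }z\in\Sigma\}=\{y\in H:\ |v(2sAy)|=1\}.
\]
As $m'\to\infty$ we have $\Theta_{m,m'}(s)\to\PP(U_m\in\Gamma)$. By monotonicity it is enough to prove that this probability tends to zero as $m\to\infty$.

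Suppose that it does not. Let $\lambda$ be the law of $X_1-X_2$ in $H/\Gamma$, and let $\tau$ be the total mass of its atoms. The atoms of $\lambda^{*m}$ have total mass $\tau^m$, so we must have $\tau=1$. The atoms of $\lambda$ generate a countable group $\mathcal G$, which we regard as discrete, and
\[
\PP(U_m\in\Gamma)=\int_{\widehat{\mathcal G}}\widehat\lambda(\zeta)^m\,d\zeta.
\]
We have $|\widehat\lambda(\zeta)|=1$ only if the character $\zeta$ is constant on the atoms. As $\lambda$ is symmetric, the constant is $\pm1$, so there are at most two such characters. By dominated convergence the Haar measure of $\widehat{\mathcal G}$ must have an atom. Thus $\mathcal G$ is finite, say of order $q$. Then $q(X_1-X_2)\in\Gamma$ almost surely, and hence $q\Sigma\subset\Gamma$. This means that $B(y,z)\in\frac\pi{qs}\ZZ$ for all $y,z\in\Sigma$, contrary to our assumption.
\end{proof}

\subsection{Average bounds}
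In the first of the following estimates it is essential that the exponent is less than one.

\begin{lemma}\label{average}
Uniformly for $x\in\RR$ and $0<\eps\le1$ we have
\begin{gather}
\int_x^{x+1}\varphi_n(s)^{9/10}\,ds\ll\frac1n,\label{average1}\\
\int_{T/n\le s\le\eps}\varphi_n(s)\,\frac{ds}s\ll\frac{\eps^{1/2}}n+n^{-9/8}.\label{average2}
\end{gather}
\end{lemma}

\begin{proof}
We use Lemma \ref{theta} with $k=D$. For $0\le s\le1$ we have $\mU_s=\mathsf b_s\mathsf k_s$, where
\[
\mathsf b_s=\frac1{\sqrt{1+s^2}}\begin{pmatrix}1+s^2&0\\s&1\end{pmatrix},\qquad
\mathsf k_s=\frac1{\sqrt{1+s^2}}\begin{pmatrix}1&s\\-s&1\end{pmatrix}.
\]
The matrices $\md_R\mathsf b_s\md_R^{-1}$ are bounded for $R\ge1$. Let $\Lambda$ be $\Lambda_M$ or $\mj\Lambda_M$. Applying Proposition \ref{GM} to $\mU_x\Lambda$, and using \eqref{alpha-facts} and \eqref{shear}, we get
\begin{equation}\label{unit}
\int_x^{x+1}\alpha(\md_R\mU_s\Lambda)^\beta\,ds\ll_\beta R^{\beta D-2}\qquad(R\ge1,\quad 2/D<\beta\le1/2).
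\end{equation}
With $R=r$ and $\beta=9/20$ this proves \eqref{average1}.

By Lemma \ref{small}, the range $s\le1/r$ contributes $\ll T^{-D/2}=n^{-9/8}$ to \eqref{average2}. Now let $1/r\le\sigma\le\eps$. We take $\beta=1/2$, apply \eqref{flip}, and substitute $s'=1/s$. The new interval is covered by $O(1/\sigma)$ unit intervals, so \eqref{unit} gives
\begin{align*}
\int_\sigma^{2\sigma}\varphi_n(s)\,\frac{ds}s&\ll r^{-D/2}\,\sigma\;\E\int_{1/(2\sigma)}^{1/\sigma}\alpha(\md_{r\sigma}\mU_{-s'}\,\mj\Lambda_M)^{1/2}\,ds'\\
&\ll r^{-D/2}(r\sigma)^{D/2-2}\le\frac{\sigma^{1/2}}n.
\end{align*}
Summing over dyadic values of $\sigma$ we obtain \eqref{average2}.
\end{proof}

Combining Proposition \ref{low}, \eqref{average2} and the decay of $g_n$, we conclude that for every pair $(X,Q)$ and $0<\eps\le1$
\begin{equation}\label{central}
\int_{|t|\le\eps n}|f_n(t,a)-g_n(t,a)|\,\frac{dt}{|t|}\ll\frac{\eps^{1/2}+o(1)}n,
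\end{equation}
with an implied constant independent of $\eps$.

\section{The Edgeworth expansion}\label{section:main}

We can now prove Theorem \ref{main}. Assume first that $(X,Q)$ is not arithmetic, and fix $0<\eps<1<K$. We apply \eqref{esseen} with $f=f_n$ and $U=Kn$. By \eqref{truncation}, \eqref{central} and the decay of $g_n$,
\[
n\sup_x|F_n(x,a)-G_n(x,a)|\ll\eps^{1/2}+\frac1K+n\int_\eps^K\varphi_n(s)\,\frac{ds}s+o(1).
\]
From \eqref{average1} we get
\[
n\int_\eps^K\varphi_n(s)\,\frac{ds}s\ll\frac K\eps\,\sup_{\eps\le s\le K}\varphi_n(s)^{1/10},
\]
which tends to zero by Lemma \ref{decay}. Letting $n\to\infty$, and then $\eps\to0$ and $K\to\infty$, we obtain (i).

Assume next that $(X,Q)$ is arithmetic, and let $\langle\Sigma\rangle$ be the group generated by $\Sigma$. Then $Q(\langle\Sigma\rangle)\subset h\ZZ$, and $S_n\in nb+\langle\Sigma\rangle$ almost surely. Since $\PP(|N|<\rho)>0$, the central limit theorem shows that for large $n$ there is $z\in nb+\langle\Sigma\rangle$ with $|z|<\rho\sqrt n$. Put $a_n=-z/\sqrt n$. The variable $Q(S_n/\sqrt n+a_n)$ takes values in $(h/n)\ZZ$ and has bounded first absolute moment. Hence half of its mass lies on $O(n)$ points, one of which has mass $\gg1/n$. As $G_n$ is continuous, this proves (ii).

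\smallskip
To deduce Corollary \ref{local}, note that $\Phi(x,a)$ is even in $a$, so that $L_3\Phi(x,0)=0$. This gives the first assertion. The second follows from \eqref{main:eq} and \eqref{G-derivatives} by taking the difference of the values at $(y+h)/n$ and $y/n$.

\section{Computing the arithmetic term}\label{section:arith}

This section contains the proof of Theorem \ref{arith}. The polynomial $m\mapsto Q(m+\omega)$ is integer-valued on $\ZZ^d$, so twice this polynomial has integer coefficients. It is therefore periodic modulo $q$ with period $2q$. Taking second differences we also see that $2A$ is an integer matrix. If $\theta$ has denominator $q$, squaring the Gauss sum gives
\[
|\mathfrak g(\theta)|^2\le(2q)^{-d}\,\#\{m\in(\ZZ/2q\ZZ)^d:\ 2Am\in q\ZZ^d\}\ll q^{-d}.
\]
The series in \eqref{def:W} is thus dominated by $\sum_qq^{1-d/2}\log q$, which converges.

The variable $\mathcal R=Q(S_n^*+\sqrt n\,a)$ takes integer values. Put $\psi(\theta)=\E\,e(\theta\mathcal R)=f_n(2\pi n\theta,a)$. For $k\in\ZZ$ we have
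\begin{equation}\label{discrete-inversion}
\PP(\mathcal R\le k)=\frac12+\mathrm{p.v.}\!\int_{-1/2}^{1/2}\psi(\theta)\,\frac{e(-\theta k)}{1-e(\theta)}\,d\theta.
\end{equation}
Fix an irrational $0<\eps<1/(2\pi)$ and a number $K>1$. Let $I\subset\RR/\ZZ$ be the set of points at distance at least $\eps$ from $0$. Let $\mathfrak M$ be the set of points within $K/n$ of a rational number with denominator at most $K$. We split \eqref{discrete-inversion} into three parts. All estimates below are uniform in $k$.

\subsection{The central arc}
Put $x_k=(k+1/2)/n$. For $|\theta|\le1/2$ we have
\[
\frac{e(-\theta k)}{1-e(\theta)}=-\frac{e(-\theta nx_k)}{2i\sin\pi\theta}=-\frac{e(-\theta nx_k)}{2\pi i\theta}+O(|\theta|).
\]
On $|\theta|<\eps$ we replace $f_n$ by $g_n$, using \eqref{central}. The term $O(|\theta|)$ then contributes $O(n^{-2})$, because $tg_n(t,a)$ is integrable. Extending the remaining integral to $\RR$ costs $O((\eps n)^{-5/2})$. By \eqref{inversion}, the constant $1/2$ and the range $|\theta|<\eps$ together give
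\begin{equation}\label{part1}
G_n(x_k,a)+O(\eps^{1/2}/n)+o(1/n).
\end{equation}

\subsection{Minor arcs}
Choose $y,z\in\Sigma$ with $b_0=2B(y,z)\ne0$. These points are atoms of $X_1-X_2$, and $b_0$ is an integer. The last statement of Lemma \ref{theta} gives $\varphi_n(2\pi\theta)^2\ll r^{-1}\alpha(\Lambda)$ for the planar lattice
\[
\Lambda=\Big\{\Big(r(l+b_0\theta j),\ \frac{b_0j}{2\pi r}\Big):\ j,l\in\ZZ\Big\},
\]
whose covolume is fixed. Suppose that $\Lambda$ has a nonzero vector of length at most $cK/r$, where $c>0$ is a small constant. For large $n$ this forces $j\ne0$, $|b_0j|\le K$ and $|l+b_0\theta j|\le K/n$, so that $\theta\in\mathfrak M$. Hence for $\theta\notin\mathfrak M$ and large $n$ we have $\alpha(\Lambda)\ll r/K$ and $\varphi_n(2\pi\theta)\ll K^{-1/2}$. By \eqref{average1}, the set $I\setminus\mathfrak M$ contributes
\begin{equation}\label{part2}
O\big(\eps^{-1}K^{-1/20}n^{-1}\big).
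\end{equation}

\subsection{Major arcs}
For large $n$ the set $I\cap\mathfrak M$ is the disjoint union of the arcs $|\theta-\theta_0|\le K/n$, where $\theta_0\in I$ has denominator $q\le K$.

Since $\Sigma$ generates $\ZZ^d$, we have $|\E\,e(\langle\xi,X\rangle)|<1$ for $\xi\notin\ZZ^d$. For such $\xi$ and any $\eta\in\RR^d$ it follows that $\E\,e(\langle\xi+\eta/\sqrt n,S_n\rangle)\to0$. Therefore the pair formed by $S_n-nb$ modulo $2q$ and by $S_n/\sqrt n$ converges in law to a uniform residue class and an independent copy of $N$. Together with \eqref{truncation} this gives
\[
\psi\Big(\theta_0+\frac t{2\pi n}\Big)=\mathfrak g(\theta_0)\,\gamma_t(a)+o(1).
\]
The convergence is uniform for $|t|\le2\pi K$ and for the admissible $a$, because the test functions involved are bounded and locally equicontinuous. As $\Phi'$ is the inverse Fourier transform of $\gamma_t\ll|t|^{-5/2}$, the arc around $\theta_0$ contributes
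\begin{equation}\label{part3}
\frac{\mathfrak g(\theta_0)}n\,\frac{e(-\theta_0k)}{1-e(\theta_0)}\,\big(\Phi'(k/n,a)+O(K^{-3/2})\big)+o(1/n).
\end{equation}

We add \eqref{part1}, \eqref{part2} and the terms \eqref{part3}. Letting first $n\to\infty$, then $K\to\infty$, and finally $\eps\to0$, we obtain
\[
\PP(\mathcal R\le k)=G_n(x_k,a)+\frac{\Phi'(k/n,a)}n\sum_{0\ne\theta\in\QQ/\ZZ}\mathfrak g(\theta)\frac{e(-\theta k)}{1-e(\theta)}+o(1/n).
\]
Given $x\in\RR$, take $k=\lfloor nx\rfloor$. Then $F_n(x,a)=\PP(\mathcal R\le k)+o(1/n)$. By \eqref{G-derivatives} we have $\Phi'(k/n,a)=\Phi'(x,a)+O(1/n)$ and
\[
G_n(x_k,a)=G_n(x,a)+\frac{\Phi'(x,a)}n\Big(\frac12-\{nx\}\Big)+o(1/n).
\]
This proves Theorem \ref{arith}.

\section{Pearson's statistic}\label{section:pearson}

We now prove Corollary \ref{pearson}. Let $H=\{y\in\RR^k:\sum_iy_i=0\}$, so that $d=k-1$, and let $B(y,z)=\sum_iy_iz_i/p_i$. Take $X=e_J-(p_1,\dots,p_k)$, where $e_1,\dots,e_k$ is the standard basis and $\PP(J=i)=p_i$. Then $\chi_n^2=Q(S_n/\sqrt n)$ and $\Sigma=\{e_i-e_j\}$.

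The values of $B$ on $\Sigma\times\Sigma$ are integer combinations of the numbers $1/p_i$, and $B(e_i-e_j,e_i-e_l)=1/p_i$ for distinct $i,j,l$. Since $\sum p_i=1$, the pair is arithmetic exactly when all $p_i$ are rational. In that case $n\chi_n^2=\sum_in_i^2/p_i-n^2$ lies in a fixed discrete subgroup of $\RR$. As in Section \ref{section:main}, $\chi^2_n$ then has an atom of mass $\gg1/n$, and the expansion fails.

In the remaining case Theorem \ref{main} applies, and we only have to compute $G_n(x,0)$. With respect to the scalar product $B$ the covariance of $X$ is the identity. Writing $z=(1-2it)^{-1}$, we therefore have $\gamma_t(y)=z^{d/2}\exp((z-1)Q(y)/2)$. Differentiating at the origin gives
\begin{align*}
L_4\gamma_t(0)&=3z^{d/2}(z-1)^2\big(\E\,Q(X)^2-d(d+2)\big),\\
L_3^2\gamma_t(0)&=z^{d/2}(z-1)^3\;\E\big(9\,Q(X_1)Q(X_2)B(X_1,X_2)+6\,B(X_1,X_2)^3\big),
\end{align*}
and $L_3\gamma_t(0)=0$. If $J_1,J_2$ are the indices corresponding to $X_1,X_2$, then $B(X_1,X_2)=\mathbf 1_{J_1=J_2}/p_{J_1}-1$. Hence
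\begin{gather*}
\E\,Q(X)^2=\Pi-2k+1,\qquad\E\,B(X_1,X_2)^3=\Pi-3k+2,\\
\E\,Q(X_1)Q(X_2)B(X_1,X_2)=\Pi-k^2,
\end{gather*}
and so
\[
g_n(t,0)=z^{d/2}\Big(1+\frac{\Pi-k^2-2k+2}{8n}(z-1)^2+\frac{5\Pi-3k^2-6k+4}{24n}(z-1)^3\Big).
\]
Since $z^{m/2}$ is the characteristic function of $\mathcal K_m$, the corollary follows.

\section{Dimension four}\label{section:four}

We end by showing that the condition $d\ge5$ in Theorem \ref{main} cannot be weakened to $d\ge4$.

\begin{prop}
Let $X\in\RR^4$ have independent coordinates, uniform on $\{-1,0,1\}$. There is a positive definite form $Q$ such that $(X,Q)$ is not arithmetic and
\[
\limsup_{n\to\infty}\;n\sup_x|F_n(x,0)-G_n(x,0)|=\infty.
\]
\end{prop}

\begin{proof}
For $\lambda\in(0,\infty)^4$ let $Q_\lambda(y)=\sum_i\lambda_iy_i^2$, and put
\[
c_n(\lambda)=\sup_{y\in\RR}\PP\big(y<Q_\lambda(S_n)<y+1\big).
\]
Each $c_n$ is lower semicontinuous, so the set $\mathcal U$ of $\lambda$ for which $nc_n(\lambda)$ is unbounded is a countable intersection of open sets.

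Suppose that $\lambda_i=(u_i/v)^2$ with positive integers $u_i,v$, and let $u=u_1u_2u_3u_4$. For odd $n$, Jacobi's theorem gives $8\sum_{l\mid n}l$ vectors $m\in\ZZ^4$ with $|m|^2=n$. The form $Q_\lambda$ takes the same value at all the corresponding points $(um_i/u_i)_{i\le4}$. By the local limit theorem for lattice distributions, $S_n$ is equal to each of these points with probability $\gg_\lambda n^{-2}$. Thus $nc_n(\lambda)\gg_\lambda\sum_{l\mid n}1/l$ for large odd $n$, and this is unbounded.

Such $\lambda$ are dense, so $\mathcal U$ is residual. By Baire's theorem it contains a point with $\lambda_1/\lambda_2\notin\QQ$, and for this point $(X,Q_\lambda)$ is not arithmetic. By \eqref{fresnel} we have $g_n(t,0)\ll(1+|t|)^{-2}$, so $\partial_xG_n$ is still bounded. A bound $F_n-G_n\ll1/n$ would therefore give $c_n(\lambda)\ll1/n$, which is false.
\end{proof}

\end{document}
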